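\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\title[Fujita-type freeness and interpolation]{Fujita-type freeness and interpolation for quasi-log canonical pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\Nqlc}{Nqlc}
\DeclareMathOperator{\Nqklt}{Nqklt}
\DeclareMathOperator{\Nklt}{Nklt}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\ms}{\mathsf m}
\newcommand{\es}{\mathsf E}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
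\newtheorem{defn}[thm]{Definition}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We give a sharp numerical criterion for a finite set to impose independent conditions on an adjoint linear system of a projective quasi-log canonical pair. The case of one point contains the freeness conjecture of Fujino and Liu in every dimension.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Fujita's freeness conjecture says that $|K_X+mL|$ is basepoint-free for $m\geq n+1$ when $L$ is an ample divisor on a smooth projective $n$-fold $X$. It was proved in the recent preprint \cite{openai}, after the general bounds of \cite{angehrn-siu}, \cite{ghidelli-lacini}, and \cite{han}, among others. Fujino and Liu had proposed a stronger, numerical version for singular and reducible varieties.

\begin{conj}[{\cite[Conjecture 1.2]{fujino-liu}}]\label{conj}
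Let $M$ be a Cartier divisor on a projective quasi-log canonical pair $[X,\omega]$, and set $N=M-\omega$. For an irreducible subvariety $Z$, let $n_Z$ be the least dimension of an irreducible component of $X$ containing $Z$. Suppose that $N^{\dim Z}\cdot Z\geq n_Z^{\dim Z}$ whenever $\dim Z>0$, with strict inequality if $Z$ is a component of $X$. Then $|M|$ has no base points.
\end{conj}

This was proved for $\dim X\leq 2$ in \cite{fujino-liu} and for $\dim X=3$ in \cite{liu-three}. A version with quadratic bounds holds in all dimensions by \cite{liu-as}.

We prove Conjecture \ref{conj} as the simplest case of a theorem about arbitrary finite sets. The hypothesis of the theorem only asks that no subvariety contain too many of the points in proportion to its degree.

\begin{thm}\label{main}
Let $[X,\omega]$ be a projective quasi-log canonical pair of dimension $n$, and let $M$ be a Cartier divisor such that $N=M-\omega$ is ample. Let $S$ be a finite set of closed points of $X$, and let $a_1,\dots,a_n$ be positive real numbers with $a_1+\dots+a_n\leq 1$. Assume that
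\begin{equation}\label{hall}
\#(S\cap Z)\leq a_1\cdots a_d\,(N^d\cdot Z)
\end{equation}
for every irreducible subvariety $Z$ of dimension $d\geq 1$, with strict inequality when $d=n$. Then the restriction map
$$
H^0(X,\mathcal O_X(M))\to \bigoplus_{P\in S}\mathcal O_X(M)\otimes\mathbb C(P)
$$
is surjective.
\end{thm}

Every reduced zero-dimensional complete intersection in $\mathbb P^n$ is a borderline case of Theorem \ref{main}. Consequently, the statement is false for every nonincreasing sequence $(a_i)$ with $\sum a_i>1$ (Example \ref{ex1}). One point and equal weights give the following.

\begin{cor}\label{cor-conj}
Conjecture \ref{conj} holds in every dimension.
\end{cor}

Unequal weights matter for larger sets. For instance, if $N\equiv tL$ with $L$ ample and Cartier and $t>n+r-1$, then the weights $(t-n+1,1,\dots,1)/t$ show that $|M|$ separates any $r$ points. The next corollary uses both the freedom in the weights and the dependence of the left-hand side of \eqref{hall} on $Z$. Here the number of points can be exponential in $t-n$.

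\begin{cor}\label{cor-cb}
Let $[X,\omega]$ be a projective quasi-log canonical pair of dimension $n$. Let $L$ and $M$ be Cartier divisors with $L$ ample and $M-\omega\equiv tL$. Let $S$ be a set of isolated points of the common zero locus of sections of $d_1L,\dots,d_nL$, where $d_1\geq\dots\geq d_n\geq 1$. Suppose that
$$
\#S<d_1\cdots d_s\,b\qquad\text{and}\qquad t\geq d_1+\dots+d_s+b+n-s-1
$$
for some $0\leq s<n$ and $b\geq 1$. Then $S$ imposes independent conditions on $|M|$.
\end{cor}

For $X=\mathbb P^n$ this is the reduced case of the generalized Cayley--Bacharach conjecture of Eisenbud, Green, and Harris \cite[Conjecture CB12]{egh}. For example, a subset of a zero-dimensional complete intersection of quadrics that fails to impose independent conditions on forms of degree $k$ has at least $2^{k+1}$ points. We mention this case to indicate the strength of Theorem \ref{main}, and we claim no priority for it. Earlier criteria for separating several points include those of Reider \cite{reider} on surfaces, of Ellia and Peskine \cite{ellia-peskine} on $\mathbb P^2$, and of \cite{angehrn-siu} and \cite{han} on smooth varieties.

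The set $S$ in Theorem \ref{main} cannot be replaced by a nonreduced subscheme (Example \ref{ex2}). In particular, we do not prove Fujita's very ampleness conjecture.

All of the above is deduced from the following construction of log canonical centers, which plays the role of \cite[Theorem 1.4]{fujino-liu}.

\begin{thm}\label{tech}
Let $X$ be a normal projective irreducible variety of dimension $n\geq1$, and let $\Delta$ be an effective $\mathbb R$-divisor with $K_X+\Delta$ $\mathbb R$-Cartier. Let $N$ be an ample $\mathbb R$-divisor and let $S$ be a nonempty finite set disjoint from $\Nklt(X,\Delta)$. Let $a_1,\dots,a_n$ be positive numbers such that \eqref{hall} holds for all $Z$, and let $\alpha>\sum a_i$. Then there is an effective $\mathbb R$-Cartier divisor $D$ such that $\alpha N-D$ is ample and
\begin{itemize}
\item[(i)] $(X,\Delta+D)$ is log canonical at some point of $S$,
\item[(ii)] each point of $S$ at which $(X,\Delta+D)$ is log canonical is a log canonical center of this pair, and
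\item[(iii)] $(X,\Delta+D)$ is not log canonical at any point of $\Nklt(X,\Delta)$.
\end{itemize}
\end{thm}

Here is the plan of the proof. We minimize a sum of exponentials of vanishing orders over bases and valuations. This idea comes from \cite{openai}, and so does the use of flag varieties to carry out the specialization argument of \cite{angehrn-siu} (Lemma \ref{special}). We use one valuation for each point of $S$, and we give a function of degree $k$ the weight $e^{-sk/m}$, where $m$ is a large integer. The logarithm $W(s)$ of the minimum then depends on a parameter $s$, and $-dW/ds$ is the average degree of the divisors produced by a minimizer.

The centers become essentially zero-dimensional when $s$ is small, so we have to lower $s$ without raising this degree too much. We do so in finitely many stages. At each stage we reweight the problem by Harder--Narasimhan filtrations of the graded pieces of the current minimizer. An entropy inequality (Lemma \ref{entropy}) bounds the total variation of the new function $W$ in terms of the ratios $\#(S\cap Z)/\deg Z$, and a mean value argument gives the next value of $s$. This reweighting is the main new ingredient.

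We work over $\mathbb C$, and subvarieties are closed. For quasi-log schemes, which were introduced in \cite{ambro}, we follow \cite[Chapter 6]{fujino-foundations}. We abbreviate log canonical to lc and quasi-log canonical to qlc.

\section{Preliminaries}\label{sec2}

We first list what we need about quasi-log schemes. A qlc center is a qlc stratum that is not an irreducible component, and $\Nqklt(X,\omega)$ is the union of the qlc centers. If $X$ is normal, $\Delta\geq0$, and $K_X+\Delta$ is $\mathbb R$-Cartier, then $[X,K_X+\Delta]$ is a quasi-log scheme. Its qlc centers are the lc centers of $(X,\Delta)$, and $\Nqlc(X,K_X+\Delta)$ is supported on the non-lc locus.

\begin{thm}\label{qlog}
Let $[X,\omega]$ be a projective quasi-log scheme, and let $X'$ be the union of $\Nqlc(X,\omega)$ and some qlc strata.
\begin{itemize}
\item[(i)] If $M$ is Cartier and $M-\omega$ is ample, then $H^i(X,\mathcal I_{X'}\otimes\mathcal O_X(M))=0$ for $i>0$.
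\end{itemize}
Suppose now that $[X,\omega]$ is qlc.
\begin{itemize}
\item[(ii)] If $X'\neq\emptyset$, then $[X',\omega|_{X'}]$ is qlc, and its qlc strata are those of $[X,\omega]$ contained in $X'$.
\item[(iii)] $X$ is seminormal, and it is normal outside $\Nqklt(X,\omega)$. The intersection of two qlc strata is a union of qlc strata.
\item[(iv)] Suppose that $X$ is irreducible. Let $\nu\colon Y\to X$ be the normalization and let $H$ be an ample $\mathbb R$-divisor on $Y$. Then there is an effective $\mathbb R$-divisor $\Delta$ with $K_Y+\Delta\sim_{\mathbb R}\nu^*\omega+H$ and $\Nklt(Y,\Delta)=\nu^{-1}\Nqklt(X,\omega)$.
\end{itemize}
\end{thm}

For (i)--(iii), see \cite[Section 6.2, Theorems 6.3.5 and 6.3.11]{fujino-foundations}. For (iv), see \cite[Theorem 1.1]{fujino-subadj}.

From here through Lemma \ref{special}, $(U,\Delta)$ is an affine klt pair, $\Delta$ is a $\mathbb Q$-divisor, $R=\mathcal O(U)$, and $\mu>0$.

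\begin{defn}[Valuations]
A \emph{valuation} means a quasi-monomial valuation $v$ of $\mathbb C(U)$ that is nonnegative on $R$ (see \cite{jonsson-mustata}). The trivial valuation is allowed. We write $A(v)$ for the log discrepancy with respect to $(U,\Delta)$. The \emph{center} of $v$ is the subvariety $Z$ defined by the ideal $\{v>0\}$, and $v$ \emph{passes through} $P$ if $P\in Z$. The quotient of ideals
$$
\gr_v^u=\{v\geq u\}/\{v>u\}
$$
is a finitely generated torsion-free $\mathcal O(Z)$-module. For $z\in Z$ and $0\neq g\in\gr^u_v$, we let $\ord_zg$ be the largest $j$ with $g\in\mathfrak m_z^j(\gr_v^u)_z$.

A \emph{tuple through} $(P_1,\dots,P_r)\in U^r$ is a sequence $\bv=(v_1,\dots,v_r)$ of valuations with $v_i$ passing through $P_i$. We set
$$
\lambda_{\bv}(f)=\min_i\bigl(v_i(f)-\mu A(v_i)\bigr)\qquad(f\in R).
$$
\end{defn}

\begin{lem}\label{perturb}
Let $v$ be a valuation whose center $Z$ has dimension $d$, and let $z\in Z$ be general. There are valuations $v^\epsilon$ through $z$, for $\epsilon>0$, with $A(v^\epsilon)=A(v)+d\epsilon$ and with the following property. If $0\neq f\in R$ has class $\bar f\in\gr_v^{v(f)}$, then $v^\epsilon(f)\geq v(f)+\epsilon\ord_z\bar f$ for all small $\epsilon$.
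\end{lem}

\begin{proof}
On some log resolution of $(U,\Delta)$, the valuation $v$ is monomial with positive weights along a stratum $T$. Take a point of $T$ over $z$ that lies on no smaller stratum and at which $T\to Z$ is smooth. Let $z_1,\dots,z_d\in\mathcal O_{U,z}$ lift a regular system of parameters of $\mathcal O_{Z,z}$. Together with the equations of the divisors defining $T$, they form part of a coordinate system at the chosen point. Let $v^\epsilon$ be the monomial valuation that keeps the old weights and gives each $z_i$ the weight $\epsilon$. It has the stated log discrepancy, and $v^\epsilon\geq v$ on $\mathcal O_{U,z}$. In this ring we can write $f=\sum_{|I|=\ord_z\bar f}z^If_I+f'$ with $v(f_I)\geq v(f)$ and $v(f')>v(f)$. The inequality follows.
\end{proof}

The next lemma is a form of the summation formula for multiplier ideals \cite{takagi}, which is used for a similar convexity statement in \cite{xu-zhuang}. We include a proof.

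\begin{lem}\label{convex}
Let $P\in U$ and $f_1,\dots,f_l\in R\setminus\{0\}$. Let $\mathcal C$ be the set of $\xi\in\mathbb R^l$ for which there is a valuation $v$ through $P$ with $\xi_j\leq v(f_j)-\mu A(v)$ for all $j$. Let $\mathcal P$ be the polytope, possibly empty, of probability vectors $p$ such that $(U,\Delta+\frac1\mu\sum p_j\Div f_j)$ is lc at $P$. Then
$$
\mathcal C=\{\xi\mid\langle p,\xi\rangle\leq0\text{ for all }p\in\mathcal P\}.
$$
\end{lem}

\begin{proof}
We begin with a claim. Suppose that $(U,\Delta;(\mathfrak a+\mathfrak b)^c)$ is klt at $P$, where $\mathfrak a,\mathfrak b$ are nonzero ideals and $c\geq0$ is rational. Then $(U,\Delta;\mathfrak a^x\mathfrak b^{c-x})$ is klt at $P$ for some rational $x\in[0,c]$.

To see this, take a log resolution $\pi\colon Y\to U$ on which $\mathfrak a+\mathfrak b$, $\mathfrak a$, and $\mathfrak b$ define divisors $G$, $G+B_1$, and $G+B_2$. The divisors $B_1$ and $B_2$ are effective and disjoint. Write $K_Y+\Delta_Y=\pi^*(K_U+\Delta)$ and put $\Theta_x=\Delta_Y+cG+xB_1+(c-x)B_2$. Let $T_i$ be the set of $x\in[0,c]$ for which a component of $B_i$ meeting $\pi^{-1}(P)$ has coefficient at least one in $\Theta_x$. Each $T_i$ is empty or a closed interval with rational endpoints, and $0\notin T_1$, $c\notin T_2$. Since $-(K_Y+\Theta_x)$ is $\pi$-nef, the connectedness theorem \cite[Theorem 5.48]{kollar-mori} gives $T_1\cap T_2=\emptyset$. So some rational $x$ lies in neither set, which proves the claim.

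Now take a log resolution of $(U,\Delta+\sum\Div f_j)$. Let $E$ run over the components of its simple normal crossing divisor whose images contain $P$. The right-hand side in the lemma is the convex cone generated by $-\mathbb R^l_{\geq0}$ and the vectors $\xi_E=(\ord_Ef_j-\mu A(E))_j$. Retracting a valuation to a monomial valuation on this model preserves the values $v(f_j)$, does not increase $A(v)$, and does not shrink the center. Hence $\mathcal C$ is a finite union of closed polyhedral subcones of this cone.

It remains to show that $\sum t_E\xi_E\in\mathcal C$ for rational $t_E\geq0$. Put $u_j=\sum t_E\ord_Ef_j$ and $A=\sum t_EA(E)$. If all $u_j$ vanish, the trivial valuation works. Otherwise take a sufficiently divisible integer $q>0$, and let $\mathfrak a$ be generated by the elements $g_j=f_j^{q/u_j}$ with $u_j>0$.

Suppose that $(U,\Delta;\mathfrak a^{A/q})$ is klt at $P$. Repeated use of the claim gives $D=\sum x_j\Div g_j$ with $x_j\geq 0$ and $\sum x_j=A/q$ such that $(U,\Delta+D)$ is klt at $P$. This contradicts $\sum t_E\ord_ED=A$. So there is a divisorial valuation $v$ through $P$ with $v(\mathfrak a)=q$ and $A(v)\leq A$. It satisfies $v(f_j)\geq u_j$ for all $j$, as required.
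\end{proof}

\begin{defn}[Filtrations]
We identify a real filtration of a finite-dimensional vector space $V$ with its order function on $V\setminus\{0\}$. A basis is \emph{adapted} to it if every step is spanned by basis vectors. Any two filtrations have a common adapted basis. For a decreasing filtration $\lambda$ and an increasing filtration $\phi$, we set
\begin{gather*}
T(V,\lambda)=\min\sum_je^{-\lambda(f_j)}=\int_{\mathbb R}e^{-u}\dim\bigl(V/\{\lambda>u\}\bigr)\,du,\\
\tr(\phi|V)=\min\sum_j\phi(f_j).
\end{gather*}
The minima run over all bases $(f_j)$ and are attained exactly at the adapted ones.
\end{defn}

\begin{lem}[{cf.~\cite[Section 4]{openai}}]\label{special}
Let $V_1,\dots,V_l\subset R$ be finite-dimensional subspaces, and let $c,c_1,\dots,c_l>0$. The set of points of $U^r$ through which there is a tuple $\bv$ with $\sum c_kT(V_k,\lambda_\bv)<c$ is a countable union of Zariski closed sets.
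\end{lem}

\begin{proof}
Given such a tuple, refine $\lambda_\bv$ to a complete flag in each $V_k$. Let $\mathfrak b_{kj}$ be the ideal generated by the $j$-dimensional member of the flag. We can choose rational numbers $0\leq u_{ikj}\leq v_i(\mathfrak b_{kj})$ and $A_i>A(v_i)$ with
$$
\sum_{k,j}c_k\exp\bigl(-\min_i(u_{ikj}-\mu A_i)\bigr)<c.
$$
There are countably many choices of such numbers. Fix one, and a sufficiently divisible integer $q>0$. For arbitrary flags put $\mathfrak a_i=\sum_{u_{ikj}>0}\mathfrak b_{kj}^{\,q/u_{ikj}}$.

There is a valuation $w$ through $z_i$ with $A(w)\leq A_i$ and $w(\mathfrak b_{kj})\geq u_{ikj}$ for all $k,j$ if and only if $\lct_{z_i}(U,\Delta;\mathfrak a_i)\leq A_i/q$. (The condition is void if all $u_{ikj}$ vanish.) Log canonical thresholds are Zariski lower semicontinuous in families, by inversion of adjunction (see \cite{kollar-pairs} and \cite{ambro-lct}). So these conditions define a closed subset of the product of $U^r$ with the flag varieties. Its projection to $U^r$ is closed. The set in the lemma is the union of these projections.
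\end{proof}

The rest of this section is linear algebra. We fix $\eta>0$ and put
\begin{equation}\label{weights}
y=e^{-\eta},\qquad \pi_k=(1-y)y^k,\qquad \kappa_k=\eta\Bigl(k-\frac y{1-y}\Bigr).
\end{equation}
Note that $\eta k-1\leq\kappa_k\leq\eta k$.

\begin{defn}[Slopes]
A \emph{degree filtration} of a complex vector space $V$ is a chain $V_0\subset V_1\subset\cdots$ of finite-dimensional subspaces whose dimensions grow at most polynomially. It need not exhaust $V$. We set
$$
\ms(V)=\sum_k\pi_k\dim V_k,\qquad \es(V)=\sum_k\pi_k\kappa_k\dim V_k.
$$
For an adapted basis $(g_j)$ of $\bigcup V_k$, these numbers equal $\sum y^{\deg g_j}$ and $\eta\sum y^{\deg g_j}\deg g_j$. Subspaces and quotients carry the induced filtrations, so that $\ms$ and $\es$ are additive.

Suppose that $V$ is a vector space over a field $\Bbbk\supset\mathbb C$. The \emph{slope} of a nonzero finite-dimensional $\Bbbk$-subquotient $F$ is $\ms(F)/\dim_\Bbbk F$. We call $F$ \emph{semistable} if no nonzero $\Bbbk$-subspace has larger slope. We call a finite-dimensional $F$ \emph{$c$-positive} if all its nonzero $\Bbbk$-quotients have slope at least $c$.
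\end{defn}

Extensions and sums of $c$-positive spaces are $c$-positive. If a $\Bbbk$-linear map raises degrees by at most $i$, then the image of a $c$-positive space is $cy^i$-positive.

\begin{lem}[Harder--Narasimhan filtration]\label{hn}
There is a finite or infinite chain $0=F_0\subset F_1\subset\cdots$ of finite-dimensional $\Bbbk$-subspaces of $V$, whose union contains every $V_k$, with the following property. The quotient $F_j/F_{j-1}$ is semistable of slope $\sigma_j>0$, where $\sigma_1>\sigma_2>\cdots$, and $F_j$ is $\sigma_j$-positive.
\end{lem}

\begin{proof}
For $c>0$, a $c$-positive subspace has dimension at most $\ms(V)/c$. So there is a largest one, $V(c)$. A subspace of least dimension among those of slope at least $c$ is $c$-positive. Hence every nonzero finite-dimensional subspace of $V/V(c)$ has slope less than $c$.

As $c$ decreases to zero, $V(c)$ runs through a chain $(F_j)$. Let $\sigma_j$ be the largest $c$ with $V(c)=F_j$. Then $F_j/F_{j-1}$ has slope at least $\sigma_j$. Its subspaces have slope at most $\sigma_j$, because $F_{j-1}=V(c)$ for $c$ slightly larger than $\sigma_j$. Finally, a line spanned by an element of $V_k$ is $y^k$-positive, so $V_k\subset V(y^k)$.
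\end{proof}

The degrees of subvarieties enter the proof through the next lemma.

\begin{lem}\label{entropy}
Let $Z$ be an irreducible subvariety of an affine space, of dimension $d$ and degree $\delta$. Let $V$ be a $\mathbb C(Z)$-vector space with a degree filtration such that $xV_k\subset V_{k+1}$ for every affine linear function $x$. If $V$ is semistable of slope $\sigma>0$, then
$$
\es(V)\geq\ms(V)\bigl(-\log\sigma+dh+\log\delta-\eta\delta\bigr),\qquad h=1+\log\frac y{1-y}.
$$
\end{lem}

\begin{proof}
Take general affine linear functions $z_1,\dots,z_d,x$, and put $\Bbbk_i=\mathbb C(z_1,\dots,z_i)$. Then $\mathbb C(Z)=\Bbbk_d(x)$ has degree $\delta$ over $\Bbbk_d$. We first show by induction on $i$ that
\begin{equation}\label{ent1}
\es(Q)\geq\ms(Q)(-\log\sigma_Q+ih)
\end{equation}
for every $\Bbbk_i$-subquotient $Q$ of $V$ that is semistable over $\Bbbk_i$ with slope $\sigma_Q>0$. For $i=0$ this holds because $y^{\deg g}\leq\sigma_Q$ for every nonzero $g\in Q$.

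Let $i>0$, and put $z=z_i$ and $\rho=\dim_{\Bbbk_i}Q$. Let $(F_j,\sigma_j)$ be the filtration of $Q$ given by Lemma \ref{hn} over $\Bbbk_{i-1}$. Fix $j\geq1$, and put
$$
\rho'=\dim_{\Bbbk_i}\Bbbk_iF_j,\qquad F^{(l)}=F_j+zF_j+\dots+z^lF_j.
$$
The $\Bbbk_{i-1}$-dimension of $F^{(l)}/F^{(l-1)}$ is nonincreasing in $l$, while that of $F^{(l)}$ is at least $(l+1)\rho'$. So each $F^{(l)}/F^{(l-1)}$ has dimension at least $\rho'$. It is also $\sigma_jy^l$-positive, being the image of $F_j$ under $z^l$. By semistability,
$$
\sigma_Q\rho'\geq\ms(\Bbbk_iF_j)\geq\ms(F_j)+\rho'\sigma_j\frac y{1-y}.
$$
Since $\ms(F_j)>0$ and $\rho'\leq\rho$, we get $\ms(F_j)\leq\rho\bigl(\sigma_Q-\sigma_jy/(1-y)\bigr)$. In terms of $t_j=1-\ms(F_j)/\ms(Q)$, this says that
$$
\frac{\sigma_j}{\sigma_Q}\cdot\frac y{1-y}\leq t_j.
$$
The numbers $t_j$ decrease from $t_0=1$ to $0$. Therefore
$$
\sum_j(t_{j-1}-t_j)\log\frac{\sigma_Q}{\sigma_j}\geq\log\frac y{1-y}-\int_0^1\log t\,dt=h.
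$$
Adding the inequalities \eqref{ent1} for the spaces $F_j/F_{j-1}$ now gives \eqref{ent1} for $Q$.

Finally, let $(F_j,\sigma_j)$ be the filtration of $V$ over $\Bbbk_d$. The space $\mathbb C(Z)F_1=\sum_{l<\delta}x^lF_1$ is $\sigma_1y^\delta$-positive over $\Bbbk_d$. Hence $\delta\sigma_jy^\delta\leq\delta\sigma_1y^\delta\leq\sigma$ for all $j$. We conclude by adding the inequalities \eqref{ent1}, with $i=d$, for the spaces $F_j/F_{j-1}$.
\end{proof}

\section{Proof}\label{sec3}

We begin with Theorem \ref{tech} and then derive the other statements of Section \ref{sec1} from it.

\begin{proof}[Proof of Theorem \ref{tech}]
We write $S=\{P_1,\dots,P_r\}$. Tuples pass through $(P_1,\dots,P_r)$ unless we say otherwise.

\begin{step}[Reductions and constants]\label{s1}
We may add a small effective $\mathbb R$-Cartier divisor to $\Delta$ and count it as part of $D$. So we may assume that $\Delta$ is a $\mathbb Q$-divisor. We may also replace $N$ by a nearby $\mathbb Q$-divisor $N'$ with $N'-N$ ample, after decreasing $\alpha$ slightly. The statement is unchanged when $(N,a_i,\alpha)$ is replaced by $(qN,a_i/q,\alpha/q)$. Thus we may assume that $N=H$ is a very ample effective Cartier divisor whose support contains $\Nklt(X,\Delta)$ and misses $S$.

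Fix $0<\varepsilon<1$. It suffices to find an effective $D\sim_{\mathbb R}t'H$ that satisfies (i) and (ii), with
\begin{equation}\label{goal}
t'\leq\frac{\sum a_i+\varepsilon}{1-\varepsilon}.
\end{equation}
Indeed, we then take $\varepsilon$ small and obtain (iii) by adding a small multiple of $H$.

We apply Section \ref{sec2} to $U=X\setminus\Supp H$. Its ring $R$ is filtered by $R_k=H^0(X,\mathcal O_X(kH))$, and $\deg f$ is the least $k\geq0$ with $f\in R_k$. The space $R_1$ consists of the affine linear functions for an embedding of $U$. The hypothesis now reads
$$
r_Z:=\#(S\cap Z)\leq a_1\cdots a_d\deg Z
$$
for $d$-dimensional irreducible $Z\subset U$. This is trivially true for $d=0$ as well.

There is a constant $C_0>0$ such that
\begin{equation}\label{izumi}
v(f)\leq C_0A(v)\deg f
\end{equation}
for all valuations $v$ and all nonzero $f\in R$. Indeed, on a fixed projective log resolution $Y$ of $(X,\Delta)$, the pullbacks of members of $|kH|$ have multiplicity $O(k)$ at every point. Moreover, the log discrepancy of $v$ on $Y$ is at most a constant times $A(v)$, because $(U,\Delta)$ is klt.

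Fix a tuple $\bw^0$ such that $w_i^0$ has center $P_i$ and $A(w_i^0)=1$. Put $b_0=\min_iw_i^0(\mathfrak m_{P_i})$ and $\tau_0=\varepsilon b_0/(3r)$. Choose $\tau_1$ larger than $\tau_0$, $2nC_0$, and all $1/a_i$. We will compare degrees with the decreasing function
$$
\theta(s)=\sum_{i=1}^n\min\{a_i,1/s\}+\frac\varepsilon{1+s},\qquad \theta(0)=\sum a_i+\varepsilon.
$$
Put $L(\tau)=\sum_i\max\{0,\log(\tau a_i)\}$ and $\gamma=\varepsilon\bigl(\log(1+\tau_0)-\frac{\tau_0}{1+\tau_0}\bigr)>0$. Integration gives
\begin{equation}\label{model}
\int_0^\tau\theta(s)\,ds\geq\tau\theta(\tau)+L(\tau)+\gamma\qquad(\tau\geq\tau_0).
\end{equation}
We put $s_0=\min\{\tau_0/2,\gamma/(5\theta(0))\}$.

Finally, let $m$ be a large integer, and put $k'=\lceil m(\log m)^2\rceil$ and $k_*=2k'$. The symbols $O$ and $o$ refer to $m\to\infty$. They depend only on the data fixed so far, and not on any later choice.
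\end{step}

\begin{step}[The minimization problem]\label{s2}
Consider a number $\mu\in[m,m+1)$ and finitely many ideals $I_\beta\subset R$ with weights $\omega_\beta>0$. We write $I_{\beta,k}=I_\beta\cap R_k$ and assume that $I_{\beta,k_*}\neq0$. For $s\geq0$, put $c_k(s)=e^{-sk/m}-e^{-s(k+1)/m}$ for $k<k_*$, and $c_{k_*}(s)=e^{-sk_*/m}$. We define
$$
\Phi(s,\bv)=\sum_\beta\omega_\beta\sum_{k=0}^{k_*}c_k(s)\,T(I_{\beta,k},\lambda_\bv),\qquad W(s)=\inf_\bv\log\Phi(s,\bv).
$$
A \emph{degree basis} is a family $(f_j)$ consisting of a basis of each $I_{\beta,k_*}$ adapted to the degree. We write $\omega_j=\omega_\beta$ when $f_j$ belongs to the basis with index $\beta$. Then
\begin{equation}\label{affine}
\Phi(s,\bv)=\min\sum_j\omega_je^{-s\deg f_j/m-\lambda_\bv(f_j)},
\end{equation}
where the minimum runs over degree bases. It is attained exactly at those adapted to $\lambda_\bv$.

We call $(\mu,I_\beta,\omega_\beta)$ a \emph{system} if $W$ stays finite when $\mu$ is slightly decreased. By \eqref{affine}, this condition does not depend on $s$, and $W$ is then continuous and nonincreasing.

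For a system, the infimum $W(s)$ is attained. To see this, let $\mathcal C_i$ and $\mathcal P_i$ be the cone and the polytope that Lemma \ref{convex} attaches to $P_i$ and a degree basis. By generic simultaneous resolution and Noetherian induction, only finitely many polytopes occur as the basis varies. So there is one degree basis such that $e^{W(s)}$ is the infimum over $\bv$ of the sum in \eqref{affine}. Decreasing $\mu$ by $\epsilon$ lowers $\log\Phi(s,\bv)$ by at least $\epsilon\min_iA(v_i)$. Hence $\min_iA(v_i)$ is bounded along a minimizing sequence. The vectors $(\lambda_\bv(f_j))_j$ are then bounded above by \eqref{izumi}, and they are bounded below because the sum is bounded. They have a limit point in the closed cone $\bigcap_i\mathcal C_i$, and this point yields a minimizer.

Let $\bv$ be a minimizer for $s=\tau>0$, and write $\lambda=\lambda_\bv$ and $\Phi=\Phi(\tau,\bv)$. Choose \emph{any} basis adapted to $\lambda$ in each $I_{\beta,k}$ with $k\leq k_*$. Give a member $f_j$ of this basis the probability $p_j=\omega_\beta c_k(\tau)e^{-\lambda(f_j)}/\Phi$. The vector $(\lambda(f_j))_j$ minimizes the function $\xi\mapsto\sum p_je^{\lambda(f_j)-\xi_j}$ on the convex cone $\bigcap_i\mathcal C_i$ attached to this whole family. Therefore
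\begin{equation}\label{first}
\sum_jp_j\lambda(f_j)=0,\qquad \sum_jp_j\lambda_\bw(f_j)\leq0\quad\text{for every tuple }\bw.
\end{equation}
The same holds for a degree basis adapted to $\lambda$, with
\begin{equation}\label{gibbs}
p_j=\omega_je^{-\tau\deg f_j/m-\lambda(f_j)}/\Phi.
\end{equation}
The polar of an intersection of polyhedral cones is the sum of the polars. So in this case
\begin{equation}\label{hull}
p\text{ lies in the convex hull of }\mathcal P_1\cup\dots\cup\mathcal P_r.
\end{equation}
With $p$ as in \eqref{gibbs}, the \emph{cost} of the minimizer is
$$
t=\frac1m\sum_jp_j\deg f_j=-\frac\partial{\partial s}\Big|_{s=\tau}\log\Phi(s,\bv).
$$
A \emph{state} consists of a system, a parameter $\tau\in[s_0,\tau_1]$, and a minimizer at $\tau$ whose cost satisfies $t\leq\theta(\tau)$.

There is a state with parameter $\tau_1$. Take $\mu=m$, the single ideal $R$ with weight one, and the tuple of trivial valuations. Since $\dim R_k$ is eventually a polynomial of degree $n$, the formula for the cost gives $t=n/\tau_1+o(1)$. Thus $t\leq\theta(\tau_1)$ and $C_0t<1/2$. For any tuple $\bw$ and any degree basis, \eqref{izumi} gives
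$$
\sum_jp_j\lambda_\bw(f_j)\leq A(w_1)(C_0mt-\mu)\leq0,
$$
and this remains true if $\mu$ is decreased to $m/2$. By Jensen's inequality, the trivial tuple is a minimizer for all these values of $\mu$, as required.
\end{step}

\begin{step}[The graded pieces of a state]\label{s3}
Fix a state and a degree basis $(f_j)$ adapted to $\lambda$. We call an index $i$ \emph{active} if $\sum q_j\lambda(f_j)=0$ for some $q\in\mathcal P_i$.

If $i$ is not active, then Lemma \ref{convex} lets us replace $v_i$ by a valuation with $v_i(f_j)-\mu A(v_i)>\lambda(f_j)$ for all $j$. We make these replacements. By minimality, the numbers $\lambda(f_j)$ do not change and the basis stays adapted. So the cost does not change, and
\begin{equation}\label{idle}
v_i(f)-\mu A(v_i)>\lambda(f)\qquad(i\text{ not active},\ 0\neq f\in I_{\beta,k_*}).
\end{equation}

Let $i$ be active, and let $Z_i$ be the center of $v_i$. We claim that
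\begin{equation}\label{degree}
\deg Z_i=O\bigl((\log m)^{2n}\bigr).
\end{equation}
We may assume that $Z_i\neq U$. With $q$ as above, put $B=\frac1\mu\sum q_j(\Div f_j+k_*H)$. This is an effective divisor on $X$. The pair $(X,\Delta+B)$ is lc at $P_i$, and $v_i(B)\geq A(v_i)$. Hence the closure of $Z_i$ is an lc center of this pair. By Theorem \ref{qlog} (i) and Castelnuovo--Mumford regularity, its union with the non-lc locus is cut out by sections of $lH$ with $l=O((\log m)^2)$. B\'ezout's theorem gives \eqref{degree}.

A \emph{piece} is a pair $G=(\beta,u)$, where $u$ is a value of $\lambda$ on $I_{\beta,k_*}\setminus\{0\}$. Its weight is $\omega_G=\omega_\beta e^{-u}/\Phi$. From now on, $Z$ runs over the distinct centers $Z_i$ with $i$ active. For a given piece, put
$$
\mathcal V_Z=\bigoplus_{i\text{ active},\ Z_i=Z}\gr_{v_i}^{u+\mu A(v_i)}\otimes_{\mathcal O(Z)}\mathbb C(Z),\qquad\mathcal V=\bigoplus_Z\mathcal V_Z.
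$$
There is a natural $R$-linear map $\ini\colon I_\beta\cap\{\lambda\geq u\}\to\mathcal V$. By \eqref{idle}, its kernel in degrees at most $k_*$ is given by $\lambda>u$. Let $G_k\subset\mathcal V$ be the image of the elements of degree at most $\min\{k,k_*\}$, and put $g_k=\sum_G\omega_G\dim G_k$.

We use \eqref{weights} with $\eta=\tau/m$. The definitions of $\Phi$ and $t$ become
\begin{equation}\label{moments}
\sum_{k\geq0}\pi_kg_k=1,\qquad\sum_{k\geq0}\pi_k\kappa_kg_k=\tau t.
\end{equation}
In particular $\sum k\pi_kg_k=O(m)$, and so
\begin{equation}\label{markov}
\sum_{k>k'/2}\pi_kg_k=O\bigl((\log m)^{-2}\bigr).
\end{equation}

Next we show that the pieces nearly split according to the centers. Give $\mathcal V_Z$ the degree filtration
$$
\mathcal V_{Z,k}=\sum_{j\leq\min\{k,k'\}}R_{k-j}\,(G_j\cap\mathcal V_Z).
$$
Then $R_1\mathcal V_{Z,k}\subset\mathcal V_{Z,k+1}$ and $\dim\mathcal V_{Z,k}\leq\dim R_k$ for all $k$, and $\mathcal V_{Z,k}\subset G_k$ for $k\leq k_*$. Put $g'_k=\sum_G\omega_G\sum_Z\dim\mathcal V_{Z,k}$. We claim that
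\begin{gather}
0\leq1-\sum_{k\leq k_*}\pi_kg'_k=O\bigl((\log m)^{-2}\bigr),\label{split}\\
\sum_{k>k_*}\pi_kg'_k\,(\eta k+\log m)=o(1).\label{tail}
\end{gather}

Number the centers $Z^1,Z^2,\dots$ by nonincreasing dimension. By \eqref{degree}, there are $l=O((\log m)^{2n})$ and $h_j\in R_l$ such that $h_j$ vanishes on $Z^{j+1},Z^{j+2},\dots$ but not on $Z^j$. Put $G^j_k=G_k\cap\bigoplus_{j'\geq j}\mathcal V_{Z^{j'}}$. For $l\leq k\leq k'$, multiplication by $h_j$ embeds $G^j_{k-l}/G^{j+1}_{k-l}$ in $\mathcal V_{Z^j,k}$. Thus $g'_k\geq g_{k-l}$ in this range, and
$$
\sum_{k\leq k_*}\pi_kg'_k\geq y^l\sum_{k\leq k'-l}\pi_kg_k.
$$
Now \eqref{split} follows from \eqref{markov}.

For \eqref{tail}, note that $g_{k'}\leq y^{-k'}$ by \eqref{moments}. Hence $g'_k\leq(k'+1)y^{-k'}\dim R_k$. The sum in \eqref{tail} is therefore at most $m^{O(1)}y^{k'}\leq m^{O(1)}e^{-s_0(\log m)^2}$.
\end{step}

\begin{step}[A filtration on each piece]\label{s4}
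We call a subspace $F\subset\mathcal V$ \emph{admissible} if $F=\bigoplus_ZF_Z$ with $F_Z$ a $\mathbb C(Z)$-subspace of $\mathcal V_Z$. For such $F$ we put
$$
\size F=\sum_Zr_Z\,(em)^{\dim Z}\dim_{\mathbb C(Z)}F_Z.
$$
For each piece, we will construct an increasing family $(F_b)_{b\in\mathbb R}$ of admissible subspaces. It will induce a filtration $\phi(g)=\min\{b\mid g\in F_b\}$ of $G_{k_*}$ and satisfy
\begin{gather}
\sum_G\omega_G\int_{\mathbb R}e^{-b}\size F_b\,db\leq1+o(1),\label{size}\\
\bar\phi:=\sum_G\omega_G\sum_{k\geq0}\pi_k\tr(\phi|G_k)\leq\tau t+L(\tau)+o(1).\label{mean}
\end{gather}

Apply Lemma \ref{hn} to $\mathcal V_Z$ over $\mathbb C(Z)$, and write $d=\dim Z$. Let $\phi_Z$ be the increasing filtration in which the $j$-th step has index
$$
b_j=-\log\sigma_j+\log\bigl(r_Z(em)^d\bigr).
$$
Then
\begin{equation}\label{sizeZ}
\int_{\mathbb R}e^{-b}\size\{\phi_Z\leq b\}\,db=\ms(\mathcal V_Z).
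\end{equation}
Also $b_j\geq-O(\log m)$, because $\sigma_j\leq\ms(\mathcal V_Z)=O(m^n)$.

In Lemma \ref{entropy} we have $h=\log(em/\tau)+o(1)$, and $\eta\deg Z=o(1)$ by \eqref{degree}. The hypothesis of the theorem gives
$$
\log\frac{r_Z\tau^d}{\deg Z}\leq\sum_{i\leq d}\log(\tau a_i)\leq L(\tau).
$$
So Lemma \ref{entropy}, summed over the semistable quotients, yields
\begin{equation}\label{meanZ}
\sum_{k\geq0}\pi_k\bigl(\tr(\phi_Z|\mathcal V_{Z,k})-\kappa_k\dim\mathcal V_{Z,k}\bigr)\leq\bigl(L(\tau)+o(1)\bigr)\ms(\mathcal V_Z).
\end{equation}
By \eqref{split} and \eqref{tail}, we have $\sum_G\omega_G\sum_Z\ms(\mathcal V_Z)=1+o(1)$.

Put $\Lambda=(n+1)\log m$. Let $F'_b$ be the smallest admissible subspace containing all $G_k$ with $\eta k+\Lambda\leq b$. Then
$$
\sum_G\omega_G\int_{\mathbb R}e^{-b}\size F'_b\,db\leq r^2(em)^ne^{-\Lambda}\sum_k\pi_kg_k=o(1).
$$
We define $F_b=F'_b+\bigoplus_Z\{\phi_Z\leq b\}$. Since size is subadditive, \eqref{size} follows from this estimate and \eqref{sizeZ}.

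By construction, $\phi\leq\kappa_k+\Lambda+1$ on $G_k$. For $k\leq k_*$, extend adapted bases of the spaces $\mathcal V_{Z,k}$ to a basis of $G_k$. This gives
\begin{align*}
\tr(\phi|G_k)-\kappa_k\dim G_k\leq{}&\sum_Z\bigl(\tr(\phi_Z|\mathcal V_{Z,k})-\kappa_k\dim\mathcal V_{Z,k}\bigr)\\
&+(\Lambda+1)\Bigl(\dim G_k-\sum_Z\dim\mathcal V_{Z,k}\Bigr).
\end{align*}
For $k>k_*$, the left-hand side is at most $(\Lambda+1)\dim G_k$.

We multiply these inequalities by $\omega_G\pi_k$ and add them. The left-hand sides add up to $\bar\phi-\tau t$ by \eqref{moments}. The terms with the factor $\Lambda+1$ add up to $O(1/\log m)$ by \eqref{split}. The remaining terms are those of \eqref{meanZ} with $k\leq k_*$. The omitted terms of \eqref{meanZ} have weighted sum at least $-o(1)$, by \eqref{tail} and the lower bound for $b_j$. This proves \eqref{mean}.
\end{step}

\begin{step}[A new system]\label{s5}
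From the given state we construct a system whose function $\widetilde W$ satisfies
\begin{equation}\label{drop}
\widetilde W(0)-\widetilde W(\tau)\leq\tau t+L(\tau)+o(1).
\end{equation}
For a positive integer $C$ and $0\neq f\in I_{\beta,k_*}$, put
$$
\chi(f)=C\lambda(f)-\phi(\ini f),
$$
where $\ini$ and $\phi$ belong to the piece $(\beta,\lambda(f))$. For large $C$, the function $\chi$ is a decreasing filtration refining $\lambda$. Each of its steps is the part of degree at most $k_*$ of an ideal $\ini^{-1}(F_b)$.

Let $\chi_1<\chi_2<\cdots$ be the values of $\chi$ on $I_{\beta,k_*}$, and put $\chi_0=-\infty$. We replace $I_\beta$ by the ideals corresponding to the steps $\{\chi\geq\chi_l\}$, with weights $\omega_\beta(e^{\chi_l}-e^{\chi_{l-1}})$. For the moment we keep $\mu$. The new function to be minimized is
\begin{equation}\label{new}
\Phi_C(s,\bw)=\sum_{\beta,k}\omega_\beta c_k(s)\min\sum_je^{\chi(f_j)-\lambda_\bw(f_j)}.
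\end{equation}
Here the minimum runs over the bases of $I_{\beta,k}$ adapted to $\chi$. The formula holds because some such basis is also adapted to $\lambda_\bw$.

We first bound $\Phi_C$ from below at $s=\tau$. A basis adapted to $\chi$ is adapted to $\lambda$. So \eqref{first} applies to the bases in \eqref{new}, and $\sum p_j\chi(f_j)=-\bar\phi$. Jensen's inequality gives, for every tuple $\bw$,
\begin{equation}\label{lower}
\log\Phi_C(\tau,\bw)\geq\log\Phi+\sum_jp_j(\lambda+\chi-\lambda_\bw)(f_j)\geq\log\Phi-\bar\phi.
\end{equation}

Next we bound the infimum of $\Phi_C$ from above at $s=0$. For active $i$, take a general point $z_i\in Z_i$ and write $d_i=\dim Z_i$. For the other $i$, put $z_i=P_i$. For an element $g=(g_i)_i$ of $G_{k_*}$, define
$$
\psi_i(g_i)=\frac{\ord_{z_i}g_i-\mu d_i}m,\qquad\psi(g)=\min_{i\text{ active}}\psi_i(g_i),
$$
with $\psi_i(0)=\infty$.

Let $F$ be one of the finitely many spaces $F_b$, and let $V_i$ be the $i$-th projection of $G_{k_*}\cap F$. The $\mathcal O(Z_i)$-module generated by $V_i$ is free at the general point $z_i$, of some rank $\rho_i\leq\dim_{\mathbb C(Z_i)}F_{Z_i}$. Counting jets at the smooth point $z_i$, we find
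$$
T(V_i,\psi_i)\leq\rho_i\,e^{\mu d_i/m}(1-e^{-1/m})^{-d_i}=(1+o(1))\,\rho_i\,(em)^{d_i}.
$$
The integral formula for $T$ shows that $T(G_{k_*}\cap F,\psi)\leq\sum_iT(V_i,\psi_i)$. At most $r_Z$ indices have $Z_i=Z$. Hence
\begin{equation}\label{jets}
T(G_{k_*}\cap F,\psi)\leq(1+o(1))\size F.
\end{equation}

Choose a basis of each $G_{k_*}$ adapted to $\phi$ and $\psi$. Lift these to bases $(f_j)$ of the spaces $I_{\beta,k_*}$. The lifted bases are adapted to $\chi$ for all large $C$. For active $i$, let $w_i=(C+1)v_i^\epsilon$ with $\epsilon=1/(m(C+1))$, where $v_i^\epsilon$ is given by Lemma \ref{perturb} at $z_i$. For the other $i$, let $w_i=(C+1)v_i$. If $C$ is large, then
$$
\lambda_\bw(f_j)\geq(C+1)\lambda(f_j)+\psi(\ini f_j)\quad\text{for all }j.
$$
Indeed, if $v_i(f_j)-\mu A(v_i)=\lambda(f_j)$, then $i$ is active and Lemma \ref{perturb} gives the required bound for $w_i$. Otherwise $w_i(f_j)-\mu A(w_i)-(C+1)\lambda(f_j)$ tends to infinity with $C$.

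At $s=0$, only $k=k_*$ contributes to \eqref{new}. Therefore, by \eqref{jets} and \eqref{size},
$$
\Phi_C(0,\bw)\leq\Phi\sum_G\omega_G\int_{\mathbb R}e^{-b}\,T(G_{k_*}\cap F_b,\psi)\,db<(1+\zeta)\Phi,
$$
where $\zeta=o(1)$ depends neither on $(z_i)$ nor on $C$.

This tuple passes through $(z_i)$, and we have to move it to $(P_i)$. The point $(z_i)$ ranges over a dense open subset of an irreducible subvariety of $U^r$ that contains $(P_i)$. By Lemma \ref{special}, applied for each large integer $C$, this open set is covered by countably many closed sets, on each of which the bound is achieved with a fixed $C$. Since $\mathbb C$ is uncountable, one of them contains the whole subvariety. So, for some $C$, there is a tuple $\bw$ through $(P_i)$ with $\Phi_C(0,\bw)<(1+\zeta)\Phi$.

Fix this $C$ and $\bw$. Increase $\mu$ so slightly that the last inequality and $\mu<m+1$ remain true. The bound \eqref{lower} holds for both the old and the new value of $\mu$, so we obtain a system. It satisfies $\widetilde W(0)-\widetilde W(\tau)\leq\bar\phi+o(1)$, and \eqref{drop} follows from \eqref{mean}.
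\end{step}

\begin{step}[Lowering the parameter]\label{s6}
Suppose that the given state has $\tau\geq\tau_0$. For the new system, put
$$
\Psi(s)=\widetilde W(s)+\int_0^s\theta(x)\,dx.
$$
Since $t\leq\theta(\tau)$, the inequalities \eqref{model} and \eqref{drop} give $\Psi(0)\leq\Psi(\tau)-\gamma/2$ for large $m$. As $\widetilde W$ is nonincreasing and $s_0\theta(0)\leq\gamma/5$, we have
$$
\Psi(s_0)\leq\Psi(0)+\gamma/5<\Psi(\tau)-\gamma/5\leq\Psi(s)\qquad(\tau-s_0\leq s\leq\tau).
$$
So the minimum of $\Psi$ on $[s_0,\tau]$ is attained at some $\tau'<\tau-s_0$.

Let $\bv'$ be a minimizer of the new system at $\tau'$. The function $\log\Phi_C(s,\bv')+\int_0^s\theta$ is at least $\Psi(s)$, with equality at $\tau'$. Hence its right derivative at $\tau'$ is nonnegative. This says that the cost of $\bv'$ is at most $\theta(\tau')$, so we have a state with parameter $\tau'$.

All estimates above are uniform over states. We may therefore repeat this construction with $m$ fixed, starting from the state found in Step \ref{s2}. After at most $\tau_1/s_0$ repetitions, we reach a state with $s_0\leq\tau<\tau_0$.
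\end{step}

\begin{step}[The divisor]\label{s7}
Take a state with $\tau<\tau_0$, and apply Step \ref{s3} to it. For each piece, let $\mathcal V^0$ be the sum of the spaces $\mathcal V_Z$ with $\dim Z=0$. Put
$$
g_k^+=\sum_G\omega_G\dim\bigl(G_k/(G_k\cap\mathcal V^0)\bigr),\qquad\nu=\sum_{k\geq0}\pi_kg_k^+.
$$
We claim that $\nu<\varepsilon$. Choose $f_0\in R_r$ that vanishes on $S$ but not on any positive-dimensional center $Z$, and put $l=\lceil m/(r\tau)\rceil$. Multiplication by $f_0^l$ is injective on $\mathcal V/\mathcal V^0$ and maps $G_{k-rl}$ into $G_k$ for $rl\leq k\leq k_*$. So we can choose the bases in \eqref{first} in such a way that the multiples of $f_0^l$ have total probability at least
$$
\sum_{rl\leq k\leq k_*}\pi_kg^+_{k-rl}=\frac\nu e+o(1).
$$
Here we used \eqref{markov}. We have $\lambda_{\bw^0}\geq-\mu$ everywhere, and $\lambda_{\bw^0}\geq b_0l-\mu$ on multiples of $f_0^l$. Thus \eqref{first} gives $b_0l(\nu/e+o(1))\leq\mu$. Therefore
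$$
\nu\leq\frac{er\tau_0}{b_0}+o(1)=\frac e3\,\varepsilon+o(1)<\varepsilon.
$$

Refine $\lambda$ by the subspaces $\mathcal V^0$, and take a degree basis $(f_j)$ adapted to this refinement. Let $p$ be as in \eqref{gibbs}, and let $J$ be the set of $j$ with $\ini f_j\in\mathcal V^0$. Then $\sum_{j\notin J}p_j=\nu$.

By \eqref{hull}, $p$ is a convex combination $\sum x_ip^{(i)}$ with $x_i>0$ and $p^{(i)}\in\mathcal P_i$, where $i$ runs over some of the indices. Each number $\sum_jp_j^{(i)}\lambda(f_j)$ is at most zero by Lemma \ref{convex}, and hence equal to zero by \eqref{first}. The indices $i$ for which $p^{(i)}$ vanishes on $J$ satisfy $\sum x_i\leq\nu$. So there is an index $i_0$ such that $q=p^{(i_0)}$ does not vanish identically on $J$ and
$$
\sum_jq_j\deg f_j\leq\frac{mt}{1-\nu}.
$$
We put
$$
D=\frac1\mu\sum_jq_j\bigl(\Div f_j+(\deg f_j)H\bigr).
$$
This effective divisor satisfies \eqref{goal}, since $t\leq\theta(0)$. The pair $(X,\Delta+D)$ is lc at $P_{i_0}$, which is (i).

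For every $i$ we have
$$
\mu\bigl(v_i(D)-A(v_i)\bigr)=\sum_jq_j\bigl(v_i(f_j)-\mu A(v_i)\bigr)\geq\sum_jq_j\lambda(f_j)=0.
$$
If $i$ is not active, the inequality is strict by \eqref{idle}. If $i$ is active and $\dim Z_i>0$, it is strict because $q_j>0$ for some $j\in J$. In both cases, $(X,\Delta+D)$ is not lc at $P_i$. So if the pair is lc at $P_i$, then $v_i$ has center $P_i$ and $v_i(D)=A(v_i)$. This gives (ii).
\end{step}
The proof of Theorem \ref{tech} is complete.
\end{proof}

We pass to qlc pairs by the reduction described in \cite[Section 1]{fujino-liu}.

\begin{proof}[Proof of Theorem \ref{main}]
We use induction on $n$, the case $n=0$ being trivial. Put $X'=\Nqklt(X,\omega)$. If $X'\neq\emptyset$, then it is a qlc pair of dimension $n'<n$. The set $S\cap X'$ satisfies the hypothesis on $X'$ with the weights $a_1,\dots,a_{n'}$, once the last of them is slightly increased. By induction and Theorem \ref{qlog} (i), sections of $M$ take arbitrary values on $S\cap X'$. It remains to prescribe values on $S\setminus X'$ by sections that vanish on $X'$.

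Let $\nu\colon Y\to X_1$ be the normalization of an irreducible component of $X$. By Theorem \ref{qlog} (ii) and (iii), we have $X_1\cap X'=\Nqklt(X_1,\omega|_{X_1})$. Since $X$ is seminormal, and normal outside $X'$, a section of $\nu^*M$ that vanishes on $\nu^{-1}(X')$ descends to $X_1$ and extends by zero to $X$. So we may work on $Y$, and we may assume that $\dim Y>0$.

After decreasing $a_n$ slightly, we can choose $\alpha$ with $\sum a_i<\alpha<1$ while \eqref{hall} still holds. Theorem \ref{qlog} (iv) gives $\Delta\geq0$ with
$$
K_Y+\Delta\sim_{\mathbb R}\nu^*\omega+(1-\alpha)\nu^*N,\qquad\Nklt(Y,\Delta)=\nu^{-1}(X').
$$
Every nonempty subset $S'$ of $\nu^{-1}(S\setminus X')$ satisfies \eqref{hall} for $\nu^*N$. Let $D$ be the divisor that Theorem \ref{tech} provides for $S'$. Then $\nu^*M-(K_Y+\Delta+D)$ is ample.

Let $Y'$ be the union of the non-lc locus of $(Y,\Delta+D)$ and those points of $S'$ that are lc centers. It contains $S'$ and $\nu^{-1}(X')$, and some $P\in S'$ is an isolated point of $Y'$. By Theorem \ref{qlog} (i), there is a section of $\nu^*M$ that is nonzero at $P$ and vanishes on $\nu^{-1}(X')$ and on $S'\setminus\{P\}$. We start with $S'=\nu^{-1}(S\setminus X')$, remove $P$, and repeat. The values of the resulting sections form a triangular matrix with nonzero diagonal, which proves the theorem.
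\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-conj}]
The divisor $N$ is ample by the Nakai--Moishezon criterion for $\mathbb R$-divisors \cite{campana-peternell}. Let $P\in X$, and let $X_P$ be the smallest qlc stratum through $P$. Put $w=\dim X_P$. Sections of $M$ on $X_P$ extend to $X$ by Theorem \ref{qlog} (i), so we may assume that $w>0$.

Every component of $X$ through $P$ contains $X_P$. Hence $n_Z\geq w$ whenever $P\in Z\subset X_P$. Moreover $N^w\cdot X_P>w^w$, because either $X_P$ is a component or $n_{X_P}>w$. Now apply Theorem \ref{main} to $[X_P,\omega|_{X_P}]$, with $S=\{P\}$ and $a_i=1/w$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-cb}]
Let $Z$ be an irreducible subvariety of dimension $k>0$ that meets $S$. One of the given sections does not vanish on $Z$. Cut $Z$ by it, and repeat with each component that meets $S$. No section is used twice along a chain of components. Hence
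\begin{equation}\label{bezout}
\#(S\cap Z)\leq d_1\cdots d_k\,(L^k\cdot Z).
\end{equation}
We apply Theorem \ref{main} with the weights $(d_1,\dots,d_s,b,1,\dots,1)/t$. For $k\leq s$, the inequality \eqref{hall} is \eqref{bezout}. For $k>s$ it holds strictly, because $\#S<d_1\cdots d_sb$ and $L^k\cdot Z\geq1$.
\end{proof}

Two examples show the limits of Theorem \ref{main}.

\begin{ex}\label{ex1}
Let $S\subset\mathbb P^n$ be a reduced complete intersection of type $d_1\geq\dots\geq d_n$, and put $t=\sum d_i$. Take $\omega=K_{\mathbb P^n}$, $N=\mathcal O(t)$, and $a_i=d_i/t$. By \eqref{bezout}, the inequality \eqref{hall} holds for all $Z$, with equality for $Z=\mathbb P^n$. By the Cayley--Bacharach theorem, $S$ does not impose independent conditions on $\mathcal O(t-n-1)$. So the strictness for $d=n$ is needed.

Any nonincreasing positive sequence with sum greater than one is termwise larger than a sequence of the form $(d_i/t)$. Hence Theorem \ref{main} fails for each such sequence of weights.
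\end{ex}

\begin{ex}\label{ex2}
Let $X=\mathbb P(1,1,1,2)\subset\mathbb P^6$ be the cone over the Veronese surface. Take $\omega=K_X$ and $M=0$, so that $N=\mathcal O(5)$, and take $(a_1,a_2,a_3)=(\frac25,\frac3{10},\frac3{10})$. The right-hand side of \eqref{hall} equals the degree in $\mathbb P^6$ for a curve, $3k/2$ for a surface in $|\mathcal O(k)|$, and $9/4$ for $X$.

A tangent vector at the vertex is a symmetric bilinear form on $H^0(X,\mathcal O(1))$. Let $\xi$ be the subscheme of length two given by a nondegenerate form. It lies on no line of $X$ and on no member of $|\mathcal O(1)|$. So the hypothesis of Theorem \ref{main} holds with $\#(S\cap Z)$ replaced by the length of $\xi\cap Z$. However, $H^0(X,\mathcal O_X)=\mathbb C$ does not surject onto $\mathcal O_\xi$.
\end{ex}

\end{document}
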